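\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Ybar}{\overline Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
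\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Galois images and the Szpiro ratio]{Endomorphism rings and Galois images of abelian varieties with bounded Szpiro ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an abelian variety of any dimension over a number field, we bound the endomorphism ring, the torsion, the minimal isogeny degrees, and the index of the ring spanned by each $\ell$-adic Galois image, in terms of the dimension, the degree of the field, and a Szpiro ratio. We then show that the generalized Szpiro conjecture over $\Q$ makes these bounds depend on the dimension and the degree alone. In particular, it implies Coleman's conjecture, the uniform boundedness conjecture and the Frey--Mazur conjecture in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Given an abelian variety $A$ over a number field $K$ and a prime $\ell$, the absolute Galois group $G_K$ acts on the Tate module through a representation
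$$\rho_{A,\ell^\infty}\colon G_K\to \Aut(T_\ell(A)).$$
Write $R_\ell(A)$ for the $\Z_\ell$-span of the image, and $\cC_\ell(A)$ for the commutant of $\End_K(A)$ in $\End(T_\ell(A))$. Faltings \cite{faltings} proved that $R_\ell(A)$ has finite index in $\cC_\ell(A)$. A classification of Galois images, in the spirit of Mazur's Program B \cite{mazur}, has to begin by deciding how these two rings vary with $A$.

For elliptic curves with complex multiplication this is well understood. The possible images were found in \cite{lozano}, and Gonz\'alez-Jim\'enez, Lozano-Robledo and York \cite{gly} list the curves with each image when the order has class number $1$ or $2$ (see \cite{ly} for adelic images over $\Q$). Two facts make a finite answer possible: only finitely many orders occur in each degree, and the image fills out the units of the commutant up to bounded index. One would like to know whether anything similar holds for all abelian varieties. The first fact then becomes Coleman's conjecture (see \cite{osz}), and the second leads, already for elliptic curves, to Serre's uniformity question.

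Let $h(A)$ be the stable Faltings height and put $h^+(A)=\max\{1,h(A)\}$. Let $\fn(A)$ be the sum of $\log p$ over the primes $p$ such that $A$ does not have potentially good reduction at some place above $p$. The \emph{Szpiro ratio} of $A$ is
$$\sigma(A)=\sup_{A'}\frac{h^+(A')}{1+\fn(A')},$$
where $A'$ runs over the non-zero abelian subvarieties of $A_{\overline K}$. If $A$ is semistable and $K$-simple, then $\sigma(A)$ is at most a constant, depending on $\dim A$ and $[K:\Q]$, times the usual quotient of $h^+(A)$ by one plus the logarithm of the conductor (Lemma \ref{lem-ratio}). Our first theorem is unconditional.

\begin{theorem}\label{thm-main}
Let $g,d,\sigma\geq 1$. There is a positive integer $C=C(g,d,\sigma)$ such that the following statements hold for all number fields $K$ of degree at most $d$ and all abelian varieties $A/K$ with $\dim A\leq g$ and $\sigma(A)\leq \sigma$.
\begin{enumerate}
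\item The rings $\End_K(A)$ and $\End_{\overline K}(A)$ belong to a finite list that depends only on $g,d,\sigma$.
\item Every abelian variety that is $K$-isogenous to $A$ is the target of a $K$-isogeny from $A$ of degree at most $C$.
\item We have $C\cdot \cC_\ell(A)\subseteq R_\ell(A)$ for every prime $\ell$. In particular, $R_\ell(A)=\cC_\ell(A)$ when $\ell\nmid C$.
\item The group $A(K)_{\rm tors}$ has order at most $C$.
\item If $B/K$ satisfies the same conditions as $A$, and $A[m]\cong B[m]$ as $G_K$-modules for some $m>C$, then $A$ and $B$ are $K$-isogenous.
\end{enumerate}
\end{theorem}

The second theorem assumes the following conjecture.

\begin{conjecture}[Generalized Szpiro conjecture; \cite{frey}, {\cite[Conj. 3.4]{hindry}}]\label{conj-szpiro}
For each $g$ there is a constant $c_g$ such that $h^+(A)\leq c_g(1+\log N_A)$ for every abelian variety $A/\Q$ of dimension $g$, where $N_A$ is the product of the primes of bad reduction.
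\end{conjecture}

The conjecture is usually stated with the conductor. This makes no difference, because the conductor exponents are bounded in terms of $g$ \cite{bk}.

\begin{theorem}\label{thm-szpiro}
Assume Conjecture \ref{conj-szpiro}. Then all five statements of Theorem \ref{thm-main} hold without any condition on Szpiro ratios, with a constant and a list that depend only on $g$ and $d$.
\end{theorem}

Theorem \ref{thm-szpiro} is not a formal consequence of Theorem \ref{thm-main}, since the conjecture does not bound $\sigma(A)$. For instance, abelian surfaces with quaternionic multiplication have $\fn(A)=0$ and arbitrarily large height.

Bounds as in (1)--(3) that grow polynomially with $h(A)$ come from the work of Masser and W\"ustholz \cite{mw} and of Gaudron and R\'emond \cite{gr}. Coleman's conjecture is known in the CM case \cite{os} and in one-parameter families (see \cite{osz}). R\'emond \cite{remond} showed that it implies uniform bounds for isogenies and torsion. For elliptic curves, (4) holds uniformly by Merel's theorem \cite{merel}, and its link with Szpiro's conjecture goes back to Frey \cite{frey} and to Hindry and Silverman \cite{hs}.

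The closest earlier work is that of Gao and Gu \cite{gg}, which follows the function field theorem of Looper and Yap \cite{looperyap}. For \emph{semistable} abelian varieties over a fixed number field, they deduce (4) and the Lang--Silverman conjecture from a weaker form of Szpiro's conjecture, and they also give explicit unconditional bounds. Our constants are not explicit. On the other hand, we allow every type of reduction, and we control endomorphisms, isogenies and Galois images. As far as we know, statements (1), (2), (3) and (5) are new for $g\geq 2$ in both theorems.

Turcas \cite{turcas} has deduced Serre's uniformity for elliptic curves from the Bombieri--Lang conjecture. He reports a proposed deduction over $\Q$ from $abc$ by Hamada, and an announcement by Alp\"oge of proofs of Vojta's conjecture and of Serre's uniformity \cite[\S\S1.4, 1.7]{turcas}. Nothing below depends on those works.

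Three examples illustrate the theorems.

\begin{example}
Let $E/K$ be an elliptic curve without CM. Apply (3) over all extensions of $K$ of degree at most $60$. For $\ell$ large in terms of $d$ and $\sigma(E)$, the module $E[\ell]$ is absolutely irreducible over each of them. By Dickson's classification, the mod-$\ell$ image contains $\operatorname{SL}(2,\mathbb F_\ell)$. Under Conjecture \ref{conj-szpiro}, the bound on $\ell$ depends only on $d$.
\end{example}

\begin{example}
Let $f$ be a newform of weight $2$ for $\Gamma_0(N)$ whose coefficient field has degree $g$. This field is $\End_\Q(A_f)\otimes\Q$. If $N$ is square-free, Theorem \ref{thm-main} bounds its discriminant in terms of $g$ and $h^+(A_f)/\log N$. Under Conjecture \ref{conj-szpiro}, only finitely many fields of degree $g$ occur, over all levels.
\end{example}

\begin{example}
Assume Conjecture \ref{conj-szpiro}. By Theorem \ref{thm-szpiro} and the implications proved in \cite{osz}, K3 surfaces $X$ over number fields $K$ of degree at most $d$ have only finitely many geometric N\'eron--Severi lattices, and $\operatorname{Br}(X_{\overline K})^{G_K}$ has bounded order. This gives the conjectures of Shafarevich and of V\'arilly-Alvarado.
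\end{example}

\subsection{Structure of the article}
Section \ref{sec-prelim} collects the results that we quote. The rest of the argument has three steps.
\begin{enumerate}
\item[(\ref{sec-towers})] Points on one twist of a high cover in a tower are fixed, modulo each ramified prime, by one and the same element of the covering group. We show that this makes their interpolation determinants highly divisible (Proposition \ref{prop-det}).
\item[(\ref{sec-moduli})] We apply this to a Shimura variety, and bound the number of principally polarized abelian varieties with a prescribed representation modulo $\ell^r$ (Theorem \ref{thm-count}).
\item[(\ref{sec-proofs})] Tate's argument then gives the Tate conjecture over an ultraproduct of number fields, and Coleman's conjecture follows.
\end{enumerate}
Section \ref{sec-table} records the order in which the constants are chosen.

The determinant method is due to Bombieri and Pila \cite{bp} and to Heath-Brown \cite{hb}. It was combined with large monodromy by Ellenberg, Lawrence and Venkatesh \cite{elv} and by Brunebarbe and Maculan \cite{bm}. They use auxiliary primes and obtain $O(H^\varepsilon)$ points of height at most $H$. We use all the ramified primes at once and obtain $O(1)$ points. Ultrafilters appear in related problems in \cite{looperyap} and \cite{xy}, and isogenous varieties are counted on a fixed Siegel modular variety in \cite{turcas}.

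\section{Preliminaries}\label{sec-prelim}

We prove the two theorems together. We allow $\sigma=\infty$, with the convention that \emph{Conjecture \ref{conj-szpiro} is assumed when $\sigma=\infty$}. Implied constants may depend on fixed varieties and on bounds for dimensions and degrees, but never on a variable point.

\subsection{Heights and reduction}\label{sec-heights}
Let $T$ be a variety over a number field $F$, with a chosen locally closed embedding in projective space and a chosen integral model. For $t\in T(\Qbar)$, we use three quantities:
\begin{itemize}
\item $h(t)$ is the absolute logarithmic Weil height;
\item $\fd(t)$ is the sum of $\log p$ over the primes that ramify in $F(t)$;
\item $\fn(t)$ is the sum of $\log p$ over the primes $p$ such that $t$ is not integral at some place above $p$.
\end{itemize}
Enlarging $F$ or changing the model alters $\fd$ and $\fn$ by $O(1)$. For a morphism $f\colon T\to T'$ we have $h(f(t))\ll 1+h(t)$. If $f$ is quasi-finite, then also $h(t)\ll 1+h(f(t))$. If $f$ is proper, then $\fn(t)=\fn(f(t))+O(1)$. If $f$ is finite \'etale, the Chevalley--Weil theorem gives
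\begin{equation}\label{eq-cw}
\fd(t)\leq \fd(f(t))+\fn(f(t))+O(1).
\end{equation}
For a polarized abelian scheme $\mathcal B\to T$ we have $\fn(\mathcal B_t)\leq \fn(t)+O(1)$. Equality holds up to $O(1)$ when the map from $T$ to the moduli space is finite.

\begin{theorem}[\cite{faltings}, \S3]\label{thm-faltings}
If the map from $T$ to the moduli space is quasi-finite, then $1+h(t)\ll h^+(\mathcal B_t)\ll 1+h(t)$.
\end{theorem}

Let $B/L$ be principally polarized, with semistable bad reduction at a finite place $v$. Let $m_v$ be the largest integer dividing the monodromy pairing at $v$. If $v\nmid\ell$ and $B[\ell^s]$ is unramified at $v$, then $\ell^s\mid m_v$ \cite[Exp. IX]{sga7}.

\begin{theorem}[\cite{djs}, Theorem A]\label{thm-djs}
We have $\sum_v m_v\log Nv\ll [L:\Q]\,h^+(B)$, where $v$ runs over the places of semistable bad reduction and the constant depends only on $\dim B$.
\end{theorem}

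Indeed, the formula in \cite{djs} expresses $h(B)$ as a sum of terms that are bounded below, plus the normalized sum of $\varrho_v\log Nv$. Here $\varrho_v$ is the second moment of the Voronoi cell of the monodromy pairing. A Voronoi cell of an integral lattice has volume at least $1$, so $\varrho_v\gg m_v$.

\subsection{Isogenies and endomorphisms}
All homomorphisms between abelian varieties over $K$, and hence all their abelian subvarieties, are defined over the field generated by their $3$-torsion \cite{silverberg92}.

\begin{theorem}[\cite{mw}, \cite{gr}]\label{thm-isogeny}
If $A$ and $B$ are isogenous over $K$, there is an isogeny between them of degree at most $c\,([K:\Q]h^+(A))^{c}$, where $c$ depends only on $\dim A$. In particular, $h^+(B)\ll h^+(A)$.
\end{theorem}

\begin{lemma}\label{lem-ratio}
Let $A_1,A_2,B$ have bounded dimension and be defined over fields of bounded degree.
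\begin{enumerate}
\item If each geometrically simple factor of $B$ is isogenous to a subvariety of a Galois conjugate of $A_1$ or $A_2$, then $\sigma(B)\ll\max\{\sigma(A_1),\sigma(A_2)\}$.
\item If $B$ is simple over its base field, then $\sigma(B)\ll h^+(B)/(1+\fn(B))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B'$ be a non-zero geometric abelian subvariety of $B$. In case (1), $B'$ is isogenous, over a field of bounded degree, to a product of subvarieties $A'_j$ of conjugates of $A_1$ and $A_2$. Then $h^+(B')\ll\sum_j h^+(A'_j)$ by Theorem \ref{thm-isogeny}, and $\fn(A'_j)\leq\fn(B')$. In case (2), the geometrically simple factors of $B$ are conjugate up to isogeny, so $\fn(B')=\fn(B)$. Also $B$ is isogenous to a product $B'\times B''$, and Faltings heights are bounded below, so $h^+(B')\ll h^+(B)$.
\end{proof}

Thus products, duals, isogenies and Weil restrictions preserve the boundedness of Szpiro ratios. We will use this without further comment.

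\begin{theorem}[Tate, Zarhin; see \cite{milne}, Ch. IV, \S2]\label{thm-tate}
Let $B$ be an abelian variety over any field $k$ of characteristic $0$. Suppose that, for every $n$, the abelian varieties $k$-isogenous to $B^n$ form finitely many $k$-isomorphism classes. Then $\End_k(B)\otimes\Z_\ell=\End_{G_k}(T_\ell(B))$.
\end{theorem}

Over any field, $(B\times B^\vee)^4$ has a principal polarization (Zarhin's trick), and $B$ has finitely many direct factors up to isomorphism \cite[Ch. I]{milne}. An order $\OO$ in a semisimple $\Q$-algebra has finitely many idempotents $e$ up to conjugation by $\OO^\times$. To see this, apply the Jordan--Zassenhaus theorem to $e\OO$ and $(1-e)\OO$.

\subsection{Functions of polynomial growth}
For $y$ in a complex affine space, let $\|y\|$ be $2$ plus the largest absolute value of a coordinate.

\begin{theorem}[\cite{bjork}]\label{thm-bjork}
Let $Z$ be a smooth closed algebraic subvariety of a complex affine space. There is an integer $c_Z\geq 0$ such that, for every integer $k\geq0$, each holomorphic function on $Z$ that is $O(\|y\|^k)$ is the restriction of a polynomial of degree at most $k+c_Z$.
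\end{theorem}

The bound is uniform in $k$ because such functions are sections of $\OO(k)$ on the normalized projective closure of $Z$. These sections form a finitely generated module over the homogeneous coordinate ring.

\subsection{Ultraproducts}
Fix a non-principal ultrafilter on the positive integers. ``Almost all $i$'' refers to it. Let $F^*$ be the ultrapower of a number field $F$, and let $\Omega$ be the ultrapower of $\Qbar$. A point $x$ over $\Omega$ of a $\Qbar$-variety is represented by a sequence of algebraic points $x^{(i)}$.

A finite extension of $F^*$ is an ultraproduct of extensions of $F$ of bounded degree. If it is Galois, then almost all of these are Galois with the same group. By \L o\'s's theorem, any finite list of algebraic conditions that holds over $\Omega$ holds for almost all $i$.

The field $\Omega$ is algebraically closed and has the cardinality of $\C$. We fix an isomorphism $\Omega\cong\C$ that is the identity on $\Qbar$.

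\subsection{Monodromy and Shimura varieties}\label{sec-shimura}
From here to the end of Section \ref{sec-moduli}, $\ell$ is a fixed odd prime. Let $\mathfrak S$ be the Siegel upper half-space and let $\Gamma=\Sp(2g,\Z)$. Let $\Gamma(r)$ be the principal congruence subgroup of level $\ell^r$. Put $\cA_g=\Gamma\backslash\mathfrak S$ and $\cA_g(r)=\Gamma(r)\backslash\mathfrak S$. A point $x\in\mathfrak S$ corresponds to a Hodge homomorphism $h_x\colon\C^\times\to\operatorname{GSp}(2g,\R)$.

\begin{theorem}[Deligne; \cite{andre}, Theorem 1; \cite{moonen}, \S3]\label{thm-monodromy}
Let $V\subseteq\cA_{g,\C}$ be irreducible, closed and of positive dimension. Let $\widehat V$ be an irreducible analytic component of its preimage in $\mathfrak S$, and let $\Lambda$ be the stabilizer of $\widehat V$ in $\Gamma$. Let $H$ be the identity component of the Zariski closure of $\Lambda$.

Then $H$ is a non-trivial semisimple $\Q$-group, and none of its $\Q$-simple factors is compact over $\R$. It is normalized by $h_x$ for every $x\in\widehat V$, and $\widehat V$ lies in one orbit of $H(\R)^+$.
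\end{theorem}

The arithmetic quotients of Hermitian symmetric domains that we use are quotients of connected Shimura varieties by finite groups. They are quasi-projective and have models over $\Qbar$ in which the special points are algebraic \cite{deligne}. The maps between them that come from homomorphisms of $\Q$-groups are algebraic and preserve special points. Special points are Zariski dense, so these maps, and the finite group actions among them, are defined over $\Qbar$.

\section{Towers with semisimple monodromy}\label{sec-towers}

Let $\fh$ be a semisimple Lie algebra over $\Q_\ell$, and let $\Delta$ be a compact open subgroup of $\Aut(\fh)$. Let $\Delta(1)\supseteq\Delta(2)\supseteq\cdots$ be open normal subgroups with trivial intersection, and put $\Delta_r=\Delta/\Delta(r)$.

A \emph{tower} is a sequence of smooth irreducible quasi-projective varieties $Y_r$ over $\Qbar$, for $r\geq1$, with compatible actions of $\Delta_r$. We require that $Y_{r+1}\to Y_r$ be finite \'etale and Galois, with group $\Delta(r)/\Delta(r+1)$. Put $Y_0=Y_1/\Delta_1$.

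By equivariant resolution of singularities, $Y_1$ has a smooth projective $\Delta_1$-equivariant compactification $\Ybar_1$ whose boundary is a simple normal crossings divisor. Embed $\Ybar_1$ in a projective space with coordinates $\xi_0,\xi_1,\ldots$. Let $\pi\colon\Ybar_r\to\Ybar_1$ be the normalization of $\Ybar_1$ in $Y_r$. The group $\Delta_r$ acts on $\Ybar_r$. For $x\in Y_r(\Qbar)$, we write $h(x)$ for $h(\pi(x))$.

By Noetherian induction, $\Ybar_1$ is a disjoint union of finitely many smooth irreducible locally closed \emph{strata} $Z$. Each has an affine open neighbourhood $U$ such that:
\begin{itemize}
\item all points of $Z$ have the same stabilizer in $\Delta_1$;
\item $U$ has \'etale coordinates $z_1,\ldots,z_n$, the ideal $I_Z$ of $Z$ is $(z_1,\ldots,z_e)$, and the boundary is $z_1\cdots z_{e_0}=0$ for some $e_0\leq e$;
\item some $\xi_\iota$ does not vanish on $U$, and $U$ is a closed subvariety of an affine space whose coordinates include the ratios $\xi_j/\xi_\iota$.
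\end{itemize}
Degrees of functions on $U$ refer to this affine embedding. Let $F$ be a number field over which all these data at level $1$ are defined. Let $F_r\supseteq F$ be an increasing sequence of number fields such that $\Ybar_r$, the action of $\Delta_r$ and the maps to lower levels are defined over $F_r$.

\subsection{Fixed points}\label{sec-fixed}
The vector fields $\partial/\partial z_j$ commute and are restrictions of polynomial vector fields. Integrating them gives an integer $c_0$ with the following property. Each $y\in Z(\C)$ has a neighbourhood $P_y$ in $U(\C)$ on which $\|\cdot\|\leq2\|y\|$, and which the $z_j$ map biholomorphically onto the polydisc of radius $\|y\|^{-c_0}$ about the image of $y$.

Over $P_y$, the map $\pi$ is branched only along $z_1\cdots z_{e_0}=0$. Hence each connected component of $\pi^{-1}(P_y)$ is a quotient of a cover obtained by extracting roots of $z_1,\ldots,z_{e_0}$. It therefore has exactly one point above each point of $Z\cap P_y$. So $\pi^{-1}(Z)\to Z$ is a topological covering. Moreover, the stabilizer in $\Delta(1)/\Delta(r)$ of any point of $\Ybar_r$ is abelian.

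For $\gamma\in\Delta_r$, let $Z_\gamma$ be the set of fixed points of $\gamma$ in $\pi^{-1}(Z)$. If it is not empty, then $\gamma$ fixes $Z$ pointwise, and so acts as a deck transformation of this covering. Thus $Z_\gamma$ is open and closed in $\pi^{-1}(Z)$. Let $\nu(Z,\gamma)$ be the number of points of $Z_\gamma$ above a point of $Z$, each counted with the local degree of $\pi$. This number does not depend on the point.

\begin{lemma}\label{lem-few}
Let $r_0\geq1$ and $\varepsilon>0$. If $r$ is large enough, then
$$\nu(Z,\gamma)\leq\varepsilon\,[\Delta(1):\Delta(r)]$$
for every stratum $Z$ and every $\gamma\in\Delta_r$ outside $\Delta(r_0)/\Delta(r)$.
\end{lemma}

\begin{proof}
Choose compatible points $x_r\in\Ybar_r$ above a point of $Z$, and let $\Sigma\subseteq\Delta$ be their common stabilizer. Then $\Sigma\cap\Delta(1)$ is abelian. By compactness, $\Sigma$ maps onto the stabilizer of $x_r$ in $\Delta_r$. Let $\mu$ be the Haar probability measure on $\Delta(1)$. For $\gamma\in\Delta$ we have
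$$\frac{\nu(Z,\gamma)}{[\Delta(1):\Delta(r)]}=\mu\{\eta:\eta^{-1}\gamma\eta\in\Sigma\Delta(r)\}.$$
These are continuous functions of $\gamma$, and they decrease with $r$ to $\mu\{\eta:\eta^{-1}\gamma\eta\in\Sigma\}$. By Dini's theorem on the compact set $\Delta\smallsetminus\Delta(r_0)$, it suffices to show that this limit is zero when $\gamma\neq1$.

Suppose that it is positive. Let $G$ be the identity component of the algebraic group $\Aut(\fh)$, and let $\overline\Sigma$ be the Zariski closure of $\Sigma$. A set of positive measure is Zariski dense in some coset of $G$. So there is a conjugate $\gamma'$ of $\gamma$ such that $\eta^{-1}\gamma'\eta\in\overline\Sigma$ for all $\eta\in G$.

The commutators of $\gamma'$ with the elements of $G$ generate a connected normal subgroup of $G$ contained in $\overline\Sigma$. This subgroup is semisimple. It is non-trivial, because $\gamma'$ acts non-trivially on $\fh$. But the identity component of $\overline\Sigma$ is commutative, a contradiction.
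\end{proof}

\subsection{Approximation near the fixed points}
The point of the next lemma is that the constant $c$ does not depend on $r$.

\begin{lemma}\label{lem-approx}
There is a constant $c$, depending only on the strata and their charts, with the following property. Let $r\geq1$, $\gamma\in\Delta_r$ and $j\geq0$. Let $f$ be a regular function on $\pi^{-1}(U)$, and put $\nu=\nu(Z,\gamma)$. Then there is a number $\kappa$ such that, for every $t\geq1$, there are functions $q_0,\ldots,q_{\nu-1}\in\Qbar[U]$ of degree at most $\kappa+ct$ with
$$f^j-\sum_{j'<\nu}q_{j'}f^{j'}\in I_Z^t\,\OO_{\Ybar_r,x}\qquad\text{for all }x\in Z_\gamma.$$
\end{lemma}

\begin{proof}
We may assume $\nu>0$. For $y\in Z(\C)$ and $y'\in P_y$, put
$$Q(y',T)=\prod_{x'}(T-f(x')).$$
Here $x'$ runs, with multiplicity, over the points above $y'$ in those components of $\pi^{-1}(P_y)$ that meet $Z_\gamma$. This polynomial is monic of degree $\nu$, and its coefficients are holomorphic on $P_y$. Their germs along $Z$ do not depend on $y$.

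Let $\sum_{j'<\nu}\varphi_{j'}T^{j'}$ be the remainder of $T^j$ modulo $Q$. Then $f^j=\sum\varphi_{j'}f^{j'}$ near $Z_\gamma$. Since $f$ is integral over $\Qbar[U]$, there is an integer $\kappa\geq0$ such that $|\varphi_{j'}|\ll\|y\|^\kappa$ on $P_y$, uniformly in $y$.

Fix $\varphi=\varphi_{j'}$. We construct polynomials $q^{[u]}$, starting from $q^{[0]}=0$, such that $\psi=\varphi-q^{[u]}$ vanishes to order $u$ along $Z$ and is $O(\|y\|^{\kappa+uc_Z})$ on $P_y$.

Suppose that $q^{[u]}$ is given. Let $\alpha$ be a multi-index of length $u$ in the variables $z_1,\ldots,z_e$. By Cauchy's inequality on $P_y$, the holomorphic function $\partial^\alpha\psi/\alpha!$ on $Z$ is $O(\|y\|^{\kappa+uc_Z+uc_0})$. By Theorem \ref{thm-bjork}, it is the restriction of a polynomial $p_\alpha$ of degree at most $\kappa+(u+1)c_Z+uc_0$. Put
$$q^{[u+1]}=q^{[u]}+\sum_\alpha p_\alpha z^\alpha.$$
Then $\varphi-q^{[u+1]}$ vanishes to order $u+1$ along $Z$. Since $|z^\alpha|\leq\|y\|^{-uc_0}$ on $P_y$, it is $O(\|y\|^{\kappa+(u+1)c_Z})$ there. This completes the induction.

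The degree of $q^{[t]}$ is at most $\kappa+ct$, where $c$ is the maximum over the strata of $c_Z+c_0+\max_j\deg z_j$. Take $q_{j'}=q^{[t]}$. The required membership holds in the analytic local rings, and hence in the algebraic ones. Finally, it is a system of linear equations over $\Qbar$ in the coefficients of the $q_{j'}$. It has a complex solution, so it has a solution over $\Qbar$.
\end{proof}

\subsection{The determinant}

\begin{proposition}\label{prop-det}
Let $W\subseteq Y_{0,\Omega}$ be irreducible, closed and of positive dimension, and let $S\subseteq Y_0(F^*)$ be a subset of $W$. The following conditions cannot all hold.
\begin{enumerate}
\item[(a)] The preimage of $W$ in $Y_r$ has at most $b$ irreducible components, where $b$ does not depend on $r$.
\item[(b)] For each $r$, there are a finite extension of $F^*$ and a subset $S_r\subseteq S$, Zariski dense in $W$, such that all preimages in $Y_r$ of points of $S_r$ are defined over that extension.
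\item[(c)] There are $r_0\geq1$ and $\sigma_0\geq1$ such that each $x\in Y_{r_0}(\Omega)$ above a point of $S$ satisfies
$$h(x^{(i)})\leq\sigma_0\bigl(1+\fd(x^{(i)})\bigr)\qquad\text{for almost all }i.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Assume all three conditions, and put $\delta=\dim W$.

\smallskip\noindent\emph{Step 1: the level.}
Put $d_1=[F:\Q]\cdot|\Delta_1|$ and $d_0=[F_{r_0}:\Q]\cdot|\Delta_{r_0}|$. Choose an integer $\theta\geq4\sigma_0d_0d_1$. Let $J$ be the number of strata.

Choose $c_W\geq1$ such that, for every chart $U$ and every $k\geq1$, the polynomials of degree at most $k$ restrict to a space of dimension at most $c_Wk^\delta$ on the part of $U$ that lies above $W$. Define $\varepsilon$ by
\begin{equation}\label{eq-eps}
J\,b\,c_W\,(2+c\theta)^\delta\,\varepsilon=\frac1{2^{\delta+1}\,\delta!}.
\end{equation}
Choose $r\geq r_0$ as in Lemma \ref{lem-few}.

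Let $W_r$ be a component of the preimage of $W$ in $Y_r$, let $W_1=\pi(W_r)$, and let $D$ be the degree of $W_r\to W_1$. The group $\Delta(1)/\Delta(r)$ acts freely on $Y_r$, so $D$ is the order of the stabilizer of $W_r$ in this group. By (a),
\begin{equation}\label{eq-D}
[\Delta(1):\Delta(r)]\leq bD.
\end{equation}

We may suppose that $\xi_0$ is not identically zero on $W_1$. Choose $a\geq1$ such that $\pi^*\OO(a)$ is very ample. Choose a section $s$ of it such that $s/\xi_0^a$ generates the function field of $W_r$ over that of $W_1$. It is enough that $s$ separate the points of one fibre. This is a non-empty open condition, so we can take $s$ over $\Qbar$. Enlarge $F_r$ so that $s$ is defined over it, keeping the original field $F_{r_0}$ in the definitions of $d_0$ and $\fd$.

\smallskip\noindent\emph{Step 2: one twist.}
Let $L$ be a finite Galois extension of $F_r^*$ containing the field given by (b). Write it as an ultraproduct of Galois extensions $L_i/F_r$.

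For each $x\in W_r$ above $S_r$, there is a function $\rho\colon\Gal(L/F_r^*)\to\Delta_r$ such that $\tau(x)=\rho(\tau)x$ for all $\tau$. There are finitely many such functions. So one of them, $\rho$, works for a Zariski dense subset $\mathcal X$ of $W_r$.

Call a finite place $w$ of $L_i$ \emph{active} if its inertia group contains an element $\tau$ with $\rho(\tau)\notin\Delta(r_0)/\Delta(r)$. Let $p_w$ be its residue characteristic. Put
$$d_w=\frac{[L_{i,w}:\Q_{p_w}]}{[L_i:\Q]},\qquad \lambda_i=\sum_{w\text{ active}}d_w\log p_w.$$

Let $x\in\mathcal X$, and let $x'$ be its image in $Y_{r_0}$. Suppose that $p$ ramifies in $F_{r_0}(x'^{(i)})$ but not in $F_r$. Then every place of $L_i$ above a ramified place of $F_{r_0}(x'^{(i)})$ over $p$ is active. That field has degree at most $d_0$, so these places have total weight at least $1/d_0$. Condition (c) now gives
\begin{equation}\label{eq-height}
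h(x^{(i)})\leq\sigma_0d_0\lambda_i+O(1)\qquad\text{for almost all }i,
\end{equation}
with a constant that does not depend on $x$ or $i$.

\smallskip\noindent\emph{Step 3: the matrix.}
Apply Lemma \ref{lem-approx} to the functions $f=s/\xi_\iota^a$, for all strata, all $\gamma\in\Delta_r$ and all $j<D$. Let $\kappa$ be valid in each of these finitely many cases. Fix an integer $k\geq\max\{\kappa,2aD\}$, and put $t=\theta k$.

For each $j<D$, choose a maximal set of monomials $\beta$ of degree $k-aj$ in the $\xi$'s that are linearly independent on $W_1$. There are at least $(k/2)^\delta/\delta!$ of them. The sections $\beta s^j$ of $\pi^*\OO(k)$ are then linearly independent on $W_r$. Their number $m$ satisfies
\begin{equation}\label{eq-m}
m\geq D\,(k/2)^\delta/\delta!.
\end{equation}
Since $\mathcal X$ is dense, there are points $x_1,\ldots,x_m\in\mathcal X$ such that the square matrix
$$\Xi=\bigl((\beta s^j)(x_\mu)\bigr)$$
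is invertible. Here the row of $x_\mu$ is computed from a choice of homogeneous coordinates for $y_\mu=\pi(x_\mu)$.

We now work at an index $i$, and drop it from the notation for points. We discard a negligible set of indices, so that $\det\Xi\neq0$ and \eqref{eq-height} holds for each $x_\mu$. We also arrange that, for each chart $U$, the monomials of degree at most $(2+c\theta)k$, evaluated at those $y_\mu$ that lie in $U$, form a matrix of rank at most $c_W(2+c\theta)^\delta k^\delta$.

Normalize $|\cdot|_w$ to extend the usual absolute value on $\Q$, and let $\|y_\mu\|_w$ be the largest absolute value of a homogeneous coordinate. The section $s$ is integral over the homogeneous coordinate ring of $\Ybar_1$. So at every place $w$ we have
\begin{equation}\label{eq-trivial}
\log|\det\Xi|_w\leq k\sum_\mu\log\|y_\mu\|_w+O(1),
\end{equation}
and the error term is zero above all primes outside a fixed finite set.

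\smallskip\noindent\emph{Step 4: the active places.}
We enlarge this finite set of primes, independently of $i$, so that the following hold outside it. The strata, the charts, the group actions and the loci $Z_\gamma$ keep their defining properties under reduction. The polynomials $q_{j'}$ have integral coefficients. Finally, the relations of Lemma \ref{lem-approx} remain valid integrally. For the last point, note that each relation says that its left side is multiplied into $I_Z^t\,\Qbar[\pi^{-1}(U)]$ by some function equal to $1$ on $Z_\gamma$. This is a single identity in an affine ring.

Let $w$ be an active place above a prime $p$ outside this set, and extend $|\cdot|_w$ to $\Qbar$. Choose $\tau$ in the inertia group such that $\gamma=\rho(\tau)$ is outside $\Delta(r_0)/\Delta(r)$. Then
$$\gamma x_\mu=\tau(x_\mu)\equiv x_\mu\pmod w\qquad\text{for every }\mu.$$
So if $y_\mu$ reduces into the stratum $Z$, then $x_\mu$ reduces into $Z_\gamma$. In that case, scale $y_\mu$ so that $\xi_\iota(y_\mu)=1$. Then $\|y_\mu\|_w=1$.

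The numbers $z_1(y_\mu),\ldots,z_e(y_\mu)$ vanish modulo $w$ and lie in a field of degree at most $d_1$. Their absolute values are therefore at most $p^{-1/d_1}$. In the row of $x_\mu$, replace each entry $(\beta f^j)(x_\mu)$ by
$$\sum_{j'<\nu(Z,\gamma)}(\beta q_{j'})(y_\mu)\,f(x_\mu)^{j'},$$
where the $q_{j'}$ are those attached to $Z$, $\gamma$ and $j$. This gives an integral matrix $\Xi'$. Each entry of $\Xi-\Xi'$ has absolute value at most $p^{-t/d_1}$.

The polynomials $\beta q_{j'}$ have degree at most $k+\kappa+ct\leq(2+c\theta)k$. So the rows of $\Xi'$ that belong to one stratum $Z$ have rank at most $\nu(Z,\gamma)\,c_W(2+c\theta)^\delta k^\delta$. By Lemma \ref{lem-few}, \eqref{eq-D}, \eqref{eq-eps} and \eqref{eq-m},
$$\operatorname{rank}\Xi'\leq J\,\varepsilon\,b\,D\,c_W(2+c\theta)^\delta k^\delta\leq m/2.$$
Expand $\det(\Xi'+(\Xi-\Xi'))$ by rows. Each non-zero term uses at least $m/2$ rows of $\Xi-\Xi'$. Undoing the scaling, we obtain
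\begin{equation}\label{eq-gain}
\log|\det\Xi|_w\leq k\sum_\mu\log\|y_\mu\|_w-\frac{mt}{2d_1}\log p.
\end{equation}

\smallskip\noindent\emph{Step 5: the product formula.}
Sum \eqref{eq-trivial} and \eqref{eq-gain} over the places of $L_i$, with their weights, and use \eqref{eq-height}. This gives
$$0\leq k\sum_\mu h(y_\mu)-\frac{mk\theta}{2d_1}\lambda_i+O(1)\leq-mk\sigma_0d_0\lambda_i+O(1).$$
So $\lambda_i$ is bounded for almost all $i$. By \eqref{eq-height} and Northcott's theorem, the images in $Y_1$ of all the points of $\mathcal X$ lie in one finite set. This contradicts the density of $\mathcal X$ in $W_r$.
\end{proof}

\section{Abelian varieties with a prescribed Galois representation}\label{sec-moduli}

Our goal in this section is Theorem \ref{thm-count}. Until its proof, suppose that we are given an irreducible closed subvariety $V\subseteq\cA_{g,\Omega}$ of positive dimension and a Zariski dense subset $S_V$ of it, with two properties:
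\begin{itemize}
\item each point of $S_V$ comes from a sequence of principally polarized abelian varieties over $\Q$ with Szpiro ratio at most $\sigma$;
\item for each $r$, the $\ell^r$-torsion of all the resulting abelian varieties over $\Q^*$ is defined over one finite extension of $\Q^*$.
\end{itemize}
We will contradict Proposition \ref{prop-det}. Note that $V$ is defined over $\Q^*$, because it has a dense set of $\Q^*$-points.

\subsection{The tower}
View $V$ as a complex variety, and take $\widehat V$, $\Lambda$ and $H$ from Theorem \ref{thm-monodromy}. Let $N$ be the normalizer of $H$ in $\Sp(2g)$, and let $H'$ be the identity component of the centralizer of $H$. Then $N^0=HH'$ is reductive.

For $x\in\widehat V$, the homomorphism $h_x$ normalizes $N^0$ and induces a Cartan involution on it. It centralizes the connected centre of $N^0$, which is therefore compact. So the $N(\R)^+$-orbit containing $\widehat V$ is a Hermitian symmetric domain
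$$X_N=X\times X',$$
where $X$ and $X'$ are the symmetric spaces of $H$ and $H'$. The set $\widehat V$ lies in a single fibre of $X_N\to X'$.

Let $\Gamma_N$ be the stabilizer of $X_N$ in $N(\Q)\cap\Gamma$. It contains $\Lambda$, and it acts on each factor. Its action on $X$, which is the set of Cartan involutions of $\operatorname{Lie}H_\R$, factors through
$$\Gamma^{\rm ad}=\Ad(\Gamma_N)\subseteq\GL(\fh_\Z),\qquad \fh_\Z=\operatorname{Lie}H\cap M_{2g}(\Z).$$
Let $\Gamma^{\rm ad}(r)$ consist of the elements that are trivial modulo $\ell^r$. For $r\geq1$ this group is torsion-free, so it acts freely on $X$. Put
$$Y_r=\Gamma^{\rm ad}(r)\backslash X.$$
Let $\Delta$ be the closure of $\Gamma^{\rm ad}$ in $\GL(\fh_\Z\otimes\Z_\ell)$, and let $\Delta(r)$ be its congruence subgroups.

\begin{lemma}\label{lem-open}
The closure of $\Ad(\Lambda)$ is open in $\Aut(\fh_\Z\otimes\Q_\ell)$. In particular, the $Y_r$ form a tower.
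\end{lemma}

\begin{proof}
The Lie algebra of this closure is normalized by a Zariski dense subgroup of $H$. So it is an ideal of $\fh_\Z\otimes\Q_\ell$. The image of $\Lambda\cap H$ in the adjoint group of the complementary ideal is both finite and Zariski dense. Hence the complementary ideal is zero.
\end{proof}

\subsection{Fields of definition}
Put $M=\Gamma_N\backslash X_N$. There is a finite map $M\to\cA_g$, and there are projections from $M$ to $Y_0$ and to $Y'=\Gamma_N\backslash X'$. Enlarge the number field $F$ of Section \ref{sec-towers} so that all three maps are defined over it. Let $V'$ be the image of $\widehat V$ in $M$. It is an irreducible component of the preimage of $V$.

\begin{lemma}\label{lem-descent}
The map $V'\to V$ is birational, and $V'$ is defined over $F^*$.
\end{lemma}

\begin{proof}
The map $\Lambda\backslash\widehat V\to V$ is generically injective. It factors through $V'$, since $\Lambda\subseteq\Gamma_N$. This proves the first claim.

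For the second, we show that $V'$ is the only irreducible closed subvariety of $M$ that maps onto $V$ and maps to a point of $Y'$. These properties are preserved by $\Aut(\Omega/F^*)$, so the claim follows.

Let $V''$ be such a subvariety. An irreducible component of its preimage in $X_N$ has the form $\gamma\widehat V$ with $\gamma\in\Gamma$, and it lies in a fibre $X\times\{x'\}$. Let $\Lambda''$ be its stabilizer in $\Gamma_N$. Since $V''\to V$ is finite, $\Lambda''$ has finite index in $\gamma\Lambda\gamma^{-1}$.

Now $\Lambda''$ fixes $x'$. The group $\Gamma_N$ is commensurable with $H(\Z)H'(\Z)$, and the stabilizer of $x'$ in $H'(\Z)$ is finite. So a subgroup of finite index in $\Lambda''$ lies in $H$. It follows that $\gamma H\gamma^{-1}\subseteq H$, that is, $\gamma\in N$. Since $\gamma X_N$ meets $X_N$, we have $\gamma\in\Gamma_N$. Hence $V''=V'$.
\end{proof}

After removing from $S_V$ the points in a proper closed subset of $V$, each point of $S_V$ lifts to a unique point of $V'$, and this point is defined over $F^*$. Let $S\subseteq Y_0(F^*)$ be the set of images of these lifts. Let $W$ be the closure of the image of $V'$ in $Y_0$. Then $S$ is dense in $W$, and $\dim W=\dim V>0$.

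\begin{lemma}\label{lem-ab}
Conditions (a) and (b) of Proposition \ref{prop-det} hold.
\end{lemma}

\begin{proof}
The group $\Delta_r$ permutes transitively the components of the preimage of $W$ in $Y_r$. One of them is the closure of the image of $\widehat V$, and it is stable under $\Lambda$. So (a) follows from Lemma \ref{lem-open}.

Let $V_r$ and $V'_r$ be the images of $\widehat V$ in $\cA_g(r)$ and in $M_r=(\Gamma_N\cap\Gamma(r))\backslash X_N$. They are components of the preimages of $V$, so they are defined over a finite extension of $\Q^*$. As before, $V'_r\to V_r$ is birational.

By hypothesis, all preimages in $V_r$ of points of $S_V$ are defined over one finite extension of $\Q^*$. So, outside a proper closed subset of $V$, the same is true of their preimages in $V'_r$. Projecting from $M_r$ to $Y_r$ gives one preimage of each corresponding point of $S$. The other preimages are its translates by $\Delta_r$, whose action is defined over a number field. This proves (b).
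\end{proof}

\subsection{The primes of potentially toric reduction}
Put $\Gamma_H=H(\R)^+\cap\Gamma(1)$ and $Y^\flat=\Gamma_H\backslash X$. The map $Y^\flat\to Y_1$ is finite \'etale.

Fix a special point $x_0'\in X'$. The inclusion of $X\times\{x_0'\}$ in $\mathfrak S$ induces a finite map $Y^\flat\to\cA_g(1)$ over $\Qbar$. For $y\in Y_1(\Qbar)$, choose a preimage $y^\flat\in Y^\flat$, and let $B_y$ be the corresponding principally polarized abelian variety. By Section \ref{sec-heights},
\begin{equation}\label{eq-By}
1+h(y)\ll h^+(B_y)\ll1+h(y),\qquad \fn(y)=\fn(B_y)+O(1).
\end{equation}
If $y$ has bounded degree, then $B_y$ is defined over a field $L$ of bounded degree, namely a field of definition of $y^\flat$. It has a full level $\ell$ structure over $L$, so it is semistable away from $\ell$.

\begin{lemma}\label{lem-toric}
Fix a bound for the degree of $y\in Y_1(\Qbar)$, and let $\varepsilon>0$. There is an $r_0$ such that
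$$\fn(y)\leq\varepsilon h(y)+\fd(x)+O(1)$$
for every $x\in Y_{r_0}(\Qbar)$ above $y$.
\end{lemma}

\begin{proof}
Let $s\geq1$. The closure of $\Gamma_H$ in $\GL(2g,\Z_\ell)$ is compact and torsion-free, and $\Ad$ has finite kernel on $H$. So $\Ad$ is injective on this closure. Hence, for $r_0$ large,
$$\Gamma_H\cap\Ad^{-1}(\Gamma^{\rm ad}(r_0))\subseteq\Gamma(s).$$
The quotient of $X$ by the group on the left is a component of $Y^\flat\times_{Y_1}Y_{r_0}$, and it maps to $\cA_g(s)$. All preimages of $y$ in $Y_{r_0}$ generate the same field over $F_{r_0}$. Therefore $B_y[\ell^s]$ is defined over the compositum of $L$, $F_{r_0}(x)$ and a fixed number field.

Let $p$ be a prime that contributes to $\fn(B_y)$ but not to $\fd(x)$. Apart from a fixed finite set of primes, there is a place $v\mid p$ of $L$ at which $B_y$ has semistable bad reduction and $B_y[\ell^s]$ is unramified. Then $m_v\geq\ell^s$. By Theorem \ref{thm-djs} and \eqref{eq-By}, the sum of $\log p$ over these primes is $\ll\ell^{-s}(1+h(y))$, with a constant independent of $s$. It remains to take $s$ large.
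\end{proof}

\subsection{The height inequality}

\begin{lemma}\label{lem-vojta}
Each point of $S$ has a preimage $y\in Y_1(\Omega)$ such that, for almost all $i$,
$$h(y^{(i)})\ll1+\fn(y^{(i)})+\fd(y^{(i)}).$$
The constant does not depend on the point or on $i$.
\end{lemma}

We work at an index $i$ and drop it from the notation. The point $y$ lies above an $F$-point of $Y_0$, so it has bounded degree.

\subsubsection{The case $\sigma=\infty$}
\begin{proof}
The Weil restriction of $B_y$ from $L$ to $\Q$ has bounded dimension and has height $[L:\Q]\,h(B_y)$. Each of its bad primes is equal to $\ell$, or ramifies in $L$, or contributes to $\fn(B_y)$. So Conjecture \ref{conj-szpiro} gives
$$h^+(B_y)\ll1+\fn(B_y)+\fd(y^\flat).$$
The lemma follows from \eqref{eq-cw} and \eqref{eq-By}.
\end{proof}

\subsubsection{The case $\sigma<\infty$}
\begin{proof}
Let $E\subseteq\Q^{2g}$ be the sum of the non-trivial irreducible representations of $H$. It is non-zero and stable under $N$. Write the derived group of $H'$ as an almost direct product $H_1H_2$, where $H_2$ is the identity component of its kernel on $E$. Correspondingly, $X'=X_1\times X_2$. Let $T_j$ be the quotient of $X_j$ by $H_j(\R)^+\cap\Gamma(1)$.

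We claim that $H_1$ is anisotropic over $\Q$, so that $T_1$ is projective. The argument is the usual count of Hodge weights (compare \cite[\S2.3]{deligne}). Suppose that a $\Q$-simple factor $H_3$ of $H_1$ is isotropic. Then none of its real simple factors is compact.

Take an irreducible $N^0$-summand of $E\otimes\Qbar$ on which $H_3$ acts non-trivially. The group $H$ also acts non-trivially on it. Every $\Q$-simple factor of $H$ has a non-compact real factor. So, after a Galois conjugation, the summand is non-trivial both on a non-compact real factor of $H$ and on a non-compact real factor of $H_3$.

The Hodge cocharacter has at least two weights on each of these two tensor factors. It therefore has at least three weights on the summand. But it has only two weights on $\C^{2g}$. This proves the claim.

The Hodge structure on $E$ depends only on the image of a point in $X\times X_1$. It determines that image, because $H\times H_1$ acts on $E$ with finite kernel. So $E\cap\Z^{2g}$ defines a polarized abelian scheme $\mathcal E\to Y^\flat\times T_1$ over $\Qbar$, whose map to the moduli space is quasi-finite.

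Let $A$ be the abelian variety that gives our point of $S_V$. Lift the corresponding point of $M$ to a point $(y^\flat,t_1,t_2)$ of $Y^\flat\times T_1\times T_2$, and let $y$ be the image of $y^\flat$ in $Y_1$. The fibre $A'$ of $\mathcal E$ at $(y^\flat,t_1)$ is an abelian subvariety of $A_{\Qbar}$. Since $T_1$ is projective, $\fn(A')\leq\fn(y)+O(1)$. By Theorem \ref{thm-faltings} and the definition of $\sigma(A)$,
$$h(y)\ll h^+(A')\leq\sigma\cdot(1+\fn(A'))\ll1+\fn(y).\qedhere$$
\end{proof}

\subsection{The counting theorem}

\begin{theorem}\label{thm-count}
Given $g$, $d$, $\sigma$ and an odd prime $\ell$, there are integers $r$ and $C$ with the following property. Let $K$ have degree at most $d$. Up to $K$-isomorphism, at most $C$ principally polarized abelian varieties $A/K$ of dimension $g$ with $\sigma(A)\leq\sigma$ have $A[\ell^r]$ isomorphic to any given $G_K$-module.
\end{theorem}

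\begin{proof}
It is enough to count geometric isomorphism classes. Indeed, two such varieties that are geometrically isomorphic become isomorphic over their common $\ell$-division field, because automorphisms act faithfully on the $\ell$-torsion. The number of these twists is bounded, since the Galois group and the automorphism group both have bounded order.

We may also assume that $K=\Q$. The torsion of the Weil restriction of $A$ is the induced module. Its geometric isomorphism class determines that of $A$ up to boundedly many choices, because a principally polarized abelian variety is uniquely a product of indecomposable ones.

Suppose that the theorem fails. Then, for every $i$, there are $i$ distinct points of $\cA_g(\Q)$ that come from varieties with Szpiro ratio at most $\sigma$ and with the same $\ell^i$-torsion module. The ultraproduct of these sets is an infinite subset of $\cA_g(\Q^*)$. For each $r$, all its members have the same $\ell^r$-division field. Let $V$ be a component of positive dimension of its Zariski closure, and let $S_V$ consist of the points of the set that lie on $V$. This is the situation considered above.

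Conditions (a) and (b) of Proposition \ref{prop-det} hold by Lemma \ref{lem-ab}. Combine Lemma \ref{lem-vojta} with Lemma \ref{lem-toric}, for $\varepsilon$ small, and use $\fd(y)\leq\fd(x)$. This gives the inequality in (c) for one preimage $x\in Y_{r_0}$ of each point of $S$. The other preimages are its translates by $\Delta_{r_0}$. They have the same value of $\fd$, and heights $\ll 1+h(x)$. So (c) holds as well, which contradicts Proposition \ref{prop-det}.
\end{proof}

\section{Endomorphisms, isogenies and Galois images}\label{sec-proofs}

We now prove Theorems \ref{thm-main} and \ref{thm-szpiro}. Each statement is proved for all $g$, $d$ and $\sigma$ before the next one.

\subsection{Endomorphism rings}
Let $K_i$ be number fields of degree at most $d$, and let $B_i/K_i$ be principally polarized abelian varieties of a fixed dimension with $\sigma(B_i)\leq\sigma$. Their ultraproduct is a principally polarized abelian variety $B$ over the ultraproduct $\K$ of the $K_i$. Its endomorphisms come from those sequences of endomorphisms that have bounded size with respect to the polarizations. We take $\ell=3$ in this subsection.

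\begin{proposition}\label{prop-tate}
We have $\End_\K(B)\otimes\Z_\ell=\End_{G_\K}(T_\ell(B))$.
\end{proposition}

\begin{proof}
We check the hypothesis of Theorem \ref{thm-tate}. By Zarhin's trick and the finiteness of direct factors, it suffices to show that the principally polarized abelian varieties $B'/\K$ isogenous to a given power of $B$ form finitely many isomorphism classes.

Each $B'$ is an ultraproduct of principally polarized varieties that are isogenous to that power of $B_i$. By Lemma \ref{lem-ratio}, their Szpiro ratios have a bound that does not depend on $B'$. Let $r$ and $C$ be given by Theorem \ref{thm-count} for this bound.

The action of $G_\K$ on $B'[\ell^r]$ factors through its image in $\Aut(T_\ell(B))$. That image is a compact $\ell$-adic Lie group, so it is topologically finitely generated. Hence only finitely many modules $B'[\ell^r]$ occur.

Suppose that one of them occurs for $C+1$ non-isomorphic $B'$. An isomorphism of polarized varieties has bounded size, so the same happens over $K_i$ for almost all $i$. This contradicts Theorem \ref{thm-count}.
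\end{proof}

\begin{proof}[Proof of (1)]
Since $\End_{\overline K}(A)$ is defined over $K(A[3])$, it suffices to treat $\End_K(A)$. Suppose that we have a sequence $A_i/K_i$ whose endomorphism rings are pairwise non-isomorphic. We may assume that the dimension is constant. Put $B_i=(A_i\times A_i^\vee)^4$ and $\OO_i=\End_{K_i}(B_i)$. Form $B/\K$ as above, and put $\OO=\End_\K(B)$.

For almost all $i$, the ring $\OO_i$ has the same rank $n$. The map $\OO_i/\ell^r\to\End_{G_{K_i}}(B_i[\ell^r])$ is injective. Passing to the ultraproduct gives submodules of $\End_{G_\K}(B[\ell^r])$ that are free of rank $n$ over $\Z/\ell^r\Z$, with surjective transition maps. So $\End_{G_\K}(T_\ell(B))$ has rank at least $n$. By Proposition \ref{prop-tate}, $\OO$ has rank at least $n$.

Represent each element of a basis of $\OO$ by a sequence of endomorphisms. For almost all $i$, this gives a ring homomorphism $\OO\to\OO_i$. It preserves traces on the Tate module, because the trace of $\varphi$ is determined by finitely many of the degrees $\deg(\varphi-m)$.

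The trace form on $\OO$ is non-degenerate, so this homomorphism is injective. By the comparison of ranks, its image has finite index. Traces are integers, so $\OO_i$ lies between $\OO$ and the dual lattice of $\OO$. Hence almost all the $\OO_i$ belong to one finite list.

Finally, $\End_{K_i}(A_i)=e_i\OO_ie_i$ for an idempotent $e_i$. Each order has finitely many idempotents up to conjugation. So almost all of these rings belong to one finite list, a contradiction.
\end{proof}

\subsection{Isogenies and Galois images}
The remaining deductions are of a known type (see \cite{remond}, \cite{osz}). We include them in order to keep track of the Szpiro ratio.

\begin{proof}[Proof of (2)]
Let $B$ be $K$-isogenous to $A$. Put $\OO=\End_K(A\times B)$, and let $e\in\OO$ be the projection onto $A$. By (1), the pair $(\OO,e)$ belongs to a finite list.

There are $\varphi\in(1-e)\OO e$ and $\psi\in e\OO(1-e)$ with $\psi\varphi=ne$ for some $n\geq1$. The least such $n$ depends only on the pair $(\OO,e)$. Then $\varphi\colon A\to B$ is an isogeny of degree at most $n^{2g}$.
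\end{proof}

\begin{proof}[Proof of (3)]
Put $T=T_\ell(A)$ and $P=A^{2\dim A}$. Identify $T_\ell(P)$ with $\End(T)$, on which $G_K$ acts by left multiplication. For $k\geq1$, the lattice
$$T_k=R_\ell(A)+\ell^k\End(T)$$
is stable under $G_K$. So it is the image of $T_\ell(P')$ under a $K$-isogeny $P'\to P$.

By (2), there is an isogeny $P\to P'$ whose degree divides an integer $n$ that depends only on $g,d,\sigma$. The composite $u\in\End_K(P)$ satisfies
$$nT_k\subseteq u(\End(T))\subseteq T_k.$$
Now $u$ commutes with left multiplication by $\cC_\ell(A)$. So $u(\End(T))$ is a left $\cC_\ell(A)$-module, and it contains $n$. Hence $n\,\cC_\ell(A)\subseteq T_k$ for every $k$, which gives $n\,\cC_\ell(A)\subseteq R_\ell(A)$.
\end{proof}

\subsection{Torsion and congruences}

\begin{proof}[Proof of (4)]
Replace $K$ by $K(A[3])$, so that all endomorphisms are defined over $K$. By (2), we may assume that $A$ is geometrically simple. If $A$ has complex multiplication, its torsion is bounded in terms of $g$ and $d$ by Silverberg's theorem \cite{silverberg88}.

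Otherwise, let $\cC$ be the commutant of $\End_K(A)$ in $\End(H_1(A(\C),\Z))$, so that $\cC_\ell(A)=\cC\otimes\Z_\ell$. By (1) and the Jordan--Zassenhaus theorem, $\cC$ belongs to a finite list of orders. The algebra $\cC\otimes\Q$ is simple, and it is not commutative because $A$ has no CM. So the two-sided ideal of $\cC$ generated by commutators contains a bounded positive integer $n_1$.

With $n$ as in the proof of (3), the integer $n^4n_1$ lies in the ideal of $R_\ell(A)$ generated by commutators. Let $P\in A(K)$ have $\ell$-power order. Then $R_\ell(A)$ acts on $\Z_\ell P$ through a commutative quotient, so $n^4n_1P=0$. Hence $A(K)_{\rm tors}\subseteq A[n^4n_1]$.
\end{proof}

\begin{proof}[Proof of (5)]
Let $P$ be the quotient of $A\times B$ by the graph of an isomorphism $A[m]\cong B[m]$. Then $A$ and $B$ embed in $P$, and $A[m]=B[m]$ inside $P$.

Suppose that $A$ and $B$ are not $K$-isogenous. After exchanging them if necessary, some $K$-simple variety $A_0$ has multiplicities $a>b$ in $A$ and $B$. Let $e$ be the central idempotent of $\End_K(P)\otimes\Q$ attached to $A_0$. By (1), $ne\in\End_K(P)$ for a bounded positive integer $n$.

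The endomorphism $ne$ acts as $n$ on the $A_0$-isotypic part of $A$, and it maps $B$ into its $A_0$-isotypic part. Counting the points of $ne(A[m])=ne(B[m])$, we get
$$(m/n)^{2a\dim A_0}\leq m^{2b\dim A_0}.$$
Hence $m\leq n^a\leq n^g$.
\end{proof}

This completes the proofs of Theorems \ref{thm-main} and \ref{thm-szpiro}.

\begin{remark}
The use of ultraproducts makes the constants ineffective. Theorem \ref{thm-szpiro} for a given $g$ uses Conjecture \ref{conj-szpiro} in higher dimensions, because of the Weil restrictions. Statement (3) controls the ring spanned by the Galois image, so it does not by itself give a uniform open image theorem for $g\geq2$.
\end{remark}

\section{Table of constants}\label{sec-table}

The proof of Proposition \ref{prop-det} depends on the order in which its data are chosen. In Table \ref{tab-constants}, each entry depends only on the entries above it.

\begin{table}[ht]
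\caption{The data in Proposition \ref{prop-det}}\label{tab-constants}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|}
\hline
Data & Source\\
\hline
strata, charts, $J$, $c$, $d_1$ & the tower at level $1$; Lemma \ref{lem-approx}\\
\hline
$\delta$, $b$, $c_W$, $r_0$, $\sigma_0$, $d_0$ & $W$, and conditions (a) and (c)\\
\hline
$\theta$, $\varepsilon$ & Step 1\\
\hline
$r$ & Lemma \ref{lem-few}\\
\hline
$D$, $a$, $s$, $L$, $\rho$, $\kappa$ & Steps 1--3\\
\hline
$k$, $t$, $m$, the polynomials $q_{j'}$ & Step 3\\
\hline
the excluded primes and the terms $O(1)$ & Steps 3 and 4\\
\hline
the index $i$ & Steps 3--5\\
\hline
\end{tabular}
\end{table}

\end{document}
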